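\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\step}[1]{\par\smallskip\noindent\textsl{#1.}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ve}{\varepsilon}

\title[Unipotent orbits at sums of two squares]{Unipotent orbits at sums of two squares and at quadratic times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37A17, Secondary: 11N35, 11N37, 37A44}
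\keywords{Sparse equidistribution, Ratner's theorem, Sums of two squares, Enveloping sieve}

\begin{document}

\begin{abstract}
Let $(u_t)$ be a unipotent flow on a finite-volume quotient of a connected Lie group, and let $x$ be any point. We prove that $u_nx$ has a limit distribution as $n$ runs through the sums of two squares. The limit is the homogeneous measure on the orbit closure, provided the flow on that closure has no non-zero rational eigenvalue. The same holds for $u_{P(\mathbf n)}x$ when $P$ is a norm form, or any rational quadratic polynomial that is not a function of a single linear form, for instance $a^2+b^2$ or $ab$. This solves the sparse equidistribution problem of Shah and Margulis for these times. No rate of equidistribution, arithmeticity or Diophantine condition is needed.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction and results}

In 1991, M.~Ratner proved in \cite{Ratner} that every orbit of a unipotent flow on a homogeneous space of finite volume is uniformly distributed in its closure. Three years later, N.~Shah \cite{Shah} extended this to polynomial trajectories with continuous time. Whether such statements survive when time is restricted to the values of a polynomial at integer points, or to a thin set like the primes, is the sparse equidistribution problem of Shah and G.~Margulis \cite{Shah,MargulisProblems}. On nilmanifolds, polynomial times were treated by A.~Leibman \cite{Leibman}. Elsewhere, progress has rested on quantitative estimates. A.~Venkatesh \cite{Venkatesh} obtained equidistribution at the times $n^{1+\gamma}$, for small $\gamma$, on compact quotients of $\SL_2(\R)$; see also \cite{FFT}. Density at almost prime times was obtained by P.~Sarnak \& A.~Ubis \cite{SU} and T.~McAdam \cite{McAdam} for horocycle and horospherical flows. Density at the times $n^{2-\delta}$ on non-compact quotients of $\SL_2(\R)$ is due to A.~Kanigowski \& M.~Radziwi\l\l{} \cite{KR}. The result closest to ours is by G.~Forni, Kanigowski \& Radziwi\l\l{} \cite{FKR}: non-periodic horocycle orbits equidistribute along the products of two primes when the lattice is $\SL_2(\Z)$ or is cocompact and arithmetic. It relies on the effective theorem of \cite{LMW}.

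A second line of work needs no rate. J.~Bourgain, Sarnak \& T.~Ziegler \cite{BSZ} for horocycle flows, and R.~Peckner \cite{Peckner} in general, proved that unipotent orbits are orthogonal to the M\"obius function. They use the criterion of H.~Daboussi and I.~K\'atai \cite{Katai}, which bounds a sum of length $X$ with a bounded multiplicative weight by $o(X)$. Such a bound is void on a set of density zero, and there are only about $X/\sqrt{\log X}$ sums of two squares up to $X$. Sparse or unbounded weights have been handled when quantitative information is available, as in \cite{CPZ}, in \cite{Matthiesen,HeWang} for nilsequences, and in \cite{RV} for $e(n\alpha)$ along sums of two squares. Our aim is to reach such weights from Ratner's qualitative theorem alone.

\medskip
Throughout, $G$ is a connected Lie group, $\Gamma$ is a lattice in $G$, and $Y=G/\Gamma$. The one-parameter subgroup $(u_t)$ is such that $\Ad u_t$ is unipotent. A probability measure on $Y$ is \emph{homogeneous} if it is the invariant measure on a closed orbit of a closed subgroup. Limit distributions are tested against bounded continuous functions. We write $\sigma_x$ for the limit distribution of $(u_tx)_{t\ge0}$, and $e(t)=e^{2\pi it}$.

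We call $x$ \emph{aperiodic} if no non-zero $F\in L^2(\sigma_x)$ satisfies $F\circ u_t=e(\alpha t)F$ for all $t$ with $\alpha\in\Q\setminus\{0\}$. This holds whenever the flow on the orbit closure is weakly mixing. In particular it holds for every point with a non-periodic horocycle orbit, for any lattice in $\SL_2(\R)$.

\subsubsection*{Orbits at sums of two squares}
Let $\mathcal B$ be the set of positive integers that are sums of two squares.

\begin{thm}\label{squares}
For every $x\in Y$ there is a probability measure $\mu$ such that, for every bounded continuous $F$,
\[
\lim_{X\to\infty}\frac1{\#(\mathcal B\cap[1,X])}\sum_{n\in\mathcal B,\ n\le X}F(u_nx)=\int F\,d\mu .
\]
It is a finite convex combination of homogeneous measures, and $\mu=\sigma_x$ when $x$ is aperiodic.
\end{thm}

The proof is in Section~\ref{SecOrbit}. We know of no earlier proof even for horocycle flows.

\subsubsection*{Orbits at polynomial times}
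For quadratic polynomials with rational coefficients, our next result leaves open only those that depend on a single linear form.

\begin{thm}\label{poly}
Let $P\in\Q[t_1,\dots,t_k]$ be one of the following.
\begin{enumerate}
\item A polynomial of degree two that is not a polynomial in one linear form.
\item The norm of $\xi+t_1\omega_1+\dots+t_k\omega_k$, where $\omega_1,\dots,\omega_k$ is a basis of a number field containing $\xi$.
\end{enumerate}
Let $\mathcal R\subset\R^k$ be bounded and Jordan measurable, with positive volume. For every $x\in Y$, the points $u_{P(\mathbf n)}x$ with $\mathbf n\in\Z^k\cap T\mathcal R$ have a limit distribution as $T\to\infty$. It does not depend on $\mathcal R$, it is a finite convex combination of homogeneous measures, and it equals $\sigma_x$ when $x$ is aperiodic.
\end{thm}

Section~\ref{SecPoly} contains the proof. Norm forms and binary forms like $a^2+b^2$ or $ab$ are the substantial cases; the others follow from the mean ergodic theorem and Weyl's inequality. Our theorems come with no rate, and they say nothing about the times $n^2$ or the primes.

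\subsubsection*{General multiplicative weights}
Let $\tau$ be the divisor function. For $A\ge1$, let $\F_A$ be the class of multiplicative functions $f$ with $|f|\le\tau^A$, and put
\[
M_f(X)=\frac{X}{\log X}\exp\Bigl(\sum_{p\le X}\frac{|f(p)|}{p}\Bigr).
\]
This is the usual upper bound for $\sum_{n\le X}|f(n)|$. It has the true order of magnitude for the characteristic function of $\mathcal B$ and for the divisor functions $\tau_k$, among many others.

\begin{thm}\label{mult}
For every $x\in Y$ there is a periodic sequence $(\mu_n)$ of homogeneous measures, constant and equal to $\sigma_x$ when $x$ is aperiodic, with the following property. If $f\in\F_A$ satisfies $\sum_p|f(p)|/p=\infty$ and $F$ is bounded and continuous, then
\[
\sum_{n\le X}f(n)\bigl(F(u_nx)-\mu_n(F)\bigr)=o(M_f(X)).
\]
\end{thm}

This is also established in Section~\ref{SecOrbit}.

\subsubsection*{An orthogonality criterion for sparse weights}
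The missing rate is replaced by a counting property. A bounded sequence $\Phi$ has \emph{polynomial complexity}, with exponent $C$, if the following holds. For every integer $\ell\ge2$ there is a set $\mathcal W_\ell\subset\mathbb C^\ell$ of size $O(\ell^C)$ such that each block $(\Phi(n+1),\dots,\Phi(n+\ell))$ lies within $O(1/\ell)$ of a member of $\mathcal W_\ell$ in the supremum norm. Exponents add under sums and products, and a dilate $\Phi(pn)$ has the same exponent as $\Phi$.

We call $\Phi$ \emph{admissible} if it has polynomial complexity and there is a $p_0$ such that
\begin{equation}\label{adm}
\sum_{n\le X}\Phi(pn)\overline{\Phi(p'n)}\,e(n\theta)=o(X)
\end{equation}
for all distinct primes $p,p'>p_0$ and all rational $\theta$.

\begin{thm}\label{criterion}
If $\Phi$ is admissible, $f\in\F_A$ and $\sum_p|f(p)|/p=\infty$, then $\sum_{n\le X}f(n)\Phi(n)=o(M_f(X))$.
\end{thm}

We prove it in Section~\ref{SecBilinear}. The link between complexity and sieves is the next inequality, proved in Section~\ref{SecSieve}.

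\begin{thm}\label{sieve}
Let $\Phi$ have polynomial complexity with exponent $C$, and let $\ve>0$. There is a $\delta=\delta(C,\ve)>0$ such that, for $1\le Q\le X^\delta$ and $X'\le X$,
\[
\sum_{q\le Q}\ \sum_{\substack{a\bmod q\\(a,q)=1}}\Bigl|\sum_{n\le X'}\Phi(n)e(an/q)\Bigr|\ll_{\Phi,\ve}XQ^{1/2+\ve}.
\]
\end{thm}

The classical large sieve gives only $XQ$, which is just too weak for our purpose.

\subsubsection*{Outline of the proof of Theorem~\ref{squares}}
\begin{enumerate}
\item Ramar\'e's identity extracts a prime factor of bounded size. We then apply Cauchy's inequality and keep the multiplicative weight through an enveloping sieve, in the sense of \cite{RR}. This combination is used for $e(n\alpha)$ by O.~Ramar\'e \& G.~K.~Viswanadham in \cite{RV}.
\item The Fourier coefficient of the enveloping sieve at $a/q$ is $O(q^{-3/4})$ times the size of its mean. By Theorem~\ref{sieve}, only bounded $q$ matter, and for those the qualitative estimate \eqref{adm} is enough.
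\item Theorem~\ref{sieve} comes from a high moment and a union bound over the blocks, as in the deduction of Sarnak's conjecture from Chowla's \cite{Sarnak}. Here the moment can be bounded unconditionally, by a lemma of H.~L.~Montgomery \& R.~C.~Vaughan \cite{MV}.
\item Unipotent orbits have polynomial complexity. Once their periodic part is removed, they split into pieces that satisfy \eqref{adm}. This step uses commensurators, following \cite{BSZ,Peckner}, and vertical characters, as in \cite{FH}.
\end{enumerate}

\section{A large sieve inequality. Proof of Theorem~\ref{sieve}}\label{SecSieve}

We write $\E$ for the mean of a periodic function on $\Z$, and $\|f\|^2=\E|f|^2$. For squarefree moduli, the next statement is the fundamental lemma of \cite{MV}.

\begin{lem}\label{MVlem}
Let $k\ge2$. For $1\le i\le k$, let $f_i(n)$ be a linear combination of the functions $e(an/q_i)$ with $(a,q_i)=1$. Then
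\[
|\E f_1\cdots f_k|\le\frac{(q_1\cdots q_k)^{1/2}}{[q_1,\dots,q_k]}\prod_i\|f_i\|.
\]
\end{lem}

\begin{proof}
For a prime $p$, let $e_1\ge\dots\ge e_k$ be its exponents in the moduli. If $e_1>e_2$ for some $p$, no sum of reduced fractions $a_i/q_i$ is an integer, and the mean vanishes.

Otherwise, view $|f_1\cdots f_k|$ as a function of the independent coordinates $n\bmod p^{e_1}$, and average over one of them. Use Cauchy's inequality on two factors with exponent $e_1$. On the other factors use $\sup|g|\le p^{e/2}\|g\|$, valid for any function $g$ of $n\bmod p^e$. Each $|f_i|$ is replaced by its $L^2$-norm in that coordinate, at the cost $p^{(e_1+\dots+e_k)/2-e_1}$. Repeating this for each prime gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sieve}]
Fix an even integer $k>C/\ve$ and put $\delta=1/(4k)$. It is enough to treat the moduli in $(\ell,2\ell]$ for an integer $\ell\in[2,Q]$. With suitable $\xi_{a,q}$ of modulus one, their contribution is
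\[
S=\sum_{n\le X'}\Phi(n)\psi(n),\qquad \psi=\sum_{\ell<q\le2\ell}\psi_q,\qquad \psi_q(n)=\sum_{(a,q)=1}\xi_{a,q}e(an/q).
\]

\step{Passing to blocks}
Since $|\psi|\le4\ell^2$, we have
\[
S=\frac1\ell\sum_{n\le X'}\sum_{j\le\ell}\Phi(n+j)\psi(n+j)+O(\ell^3).
\]
The classical large sieve gives $\sum_{n\le2X}|\psi(n)|^2\ll X\ell^2$. Replacing each block of $\Phi$ by a nearby $w\in\mathcal W_\ell$ therefore costs $O(X)$. We may assume that these $w$ have bounded entries. Put $T_w(n)=\sum_{j\le\ell}w_j\psi(n+j)$. H\"older's inequality gives
\begin{equation}\label{holder}
S\ll X+\frac X\ell\Bigl(\sum_{w\in\mathcal W_\ell}\frac1X\sum_{n\le X}|T_w(n)|^k\Bigr)^{1/k}.
\end{equation}

\step{The $k$-th moment}
Write $T_w=\sum_qT_{w,q}$ with $T_{w,q}(n)=\sum_jw_j\psi_q(n+j)$. Then $T_{w,q}\ll\ell^2$. Since $q>\ell$,
\[
\|T_{w,q}\|^2\le\sum_{a\bmod q}\Bigl|\sum_jw_je(aj/q)\Bigr|^2=q\sum_j|w_j|^2\ll\ell^2.
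\]
Expand $|T_w|^k$ into $\ell^k$ products. Each has size $O(\ell^{2k})$ and period at most $(2\ell)^k$. Replacing the average over $n\le X$ by $\E$ thus costs $O(\ell^{4k}/X)=O(1)$ in total. By Lemma~\ref{MVlem},
\[
\E|T_w|^k\ll\ell^{3k/2}\sum_{r\le(2\ell)^k}\frac{\tau(r)^k}{r}\ll\ell^{3k/2}(\log2\ell)^{2^k}.
\]
So \eqref{holder} gives $S\ll X\ell^{1/2+C/k}(\log2\ell)^{2^k/k}\ll X\ell^{1/2+\ve}$.
\end{proof}

\section{An enveloping sieve for multiplicative functions}

We first recall a mean value bound. Note that $M_h(X/d)\le2M_h(X)/d$ for $X\ge4$ and $1\le d\le\sqrt X$.

\begin{lem}\label{mean}
If $h\in\F_A$ is non-negative and $X\ge2$, then $\sum_{n\le X}h(n)\ll_AM_h(X)$. The integers whose squarefull part exceeds $B$ contribute $\ll_A(B^{-1/3}+X^{-1/6})M_h(X)$.
\end{lem}

\begin{proof}
The first bound is a case of P.~Shiu's theorem \cite{Shiu}. The second sum is at most $\sum_s\tau(s)^A\sum_{m\le X/s}h(m)$, where $s>B$ is squarefull. The inner sum is $\ll M_h(X)/s$ when $s\le\sqrt X$, and $\ll(X/s)(\log X)^{2^A}$ otherwise. It remains to use $\sum_{s>y}\tau(s)^A/s\ll y^{-2/5}$ and $M_h(X)\ge X/\log X$.
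\end{proof}

Let $c_q$ be the Ramanujan sum. The smooth truncation in the next proof is of the kind used by B.~Green \& T.~Tao in \cite[Appendix~D]{GT}.

\begin{lem}\label{envelope}
Let $\eta,\delta\in(0,1)$. There is a $K=K(A,\eta,\delta)$ with the following property. For every non-negative $h\in\F_A$ and all large $X$, there is a non-negative function $\nu=\sum_{q\le X^\delta}\gamma(q)c_q$ such that
\[
|\gamma(q)|\le Kq^{-3/4}\frac{M_h(X)}X,\qquad\sum_{n\le X}\bigl(h(n)-\nu(n)\bigr)_+\le\eta M_h(X).
\]
\end{lem}

\begin{proof}
Write $M=M_h(X)$. By Lemma~\ref{mean}, we may fix $B\ge2$ so that the integers with squarefull part larger than $B$ contribute at most $\eta M/2$ to $\sum_{n\le X}h(n)$. Put $D=X^{\delta/2}$ and $z=D^{1/v}$, where $v\ge1$ is a constant chosen below. The remaining integers satisfy $h(n)\le K_0h_1(n)h_2(n)$, where $K_0=K_0(A,B)$ and
\[
h_1(n)=\prod_{p\mid n,\ B<p\le z}h(p),\qquad h_2(n)=\prod_{p\mid n,\ p>z}h(p).
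\]
For $n\le X$ we have $h_2(n)\le K_1=2^{2Av/\delta}$.

\step{Construction}
Put $a_p=\sqrt{h(p)}$. Let $g$ be the multiplicative function supported on the squarefree products of primes in $(B,z]$, with $g(p)=a_p-1$. Fix a smooth real function $\chi$ supported in $[-1,1]$ with $\chi(0)=1$, and write $\chi(y)=\int\hat\chi(t)e^{ity}dt$. Define
\[
\beta(n)=\sum_{d\mid n}g(d)\chi\Bigl(\frac{\log d}{\log D}\Bigr)=\int\hat\chi(t)\beta_t(n)\,dt,
\]
where
\[
\beta_t(n)=\prod_{p\mid n,\ B<p\le z}\bigl(1+g(p)p^{it/\log D}\bigr).
\]
Thus $\beta_0^2=h_1$. We take $\nu=2K_0K_1\beta^2$.

\step{The majorisation}
Put
\[
\kappa=\min\Bigl(1,\frac{1+|t|}v\Bigr),\qquad \epsilon_p=2|g(p)|\min\Bigl(1,\frac{(1+|t|)\log p}{\log z}\Bigr),\qquad b_p=(a_p+\epsilon_p)^2,
\]
and let $E_t(n)$ be the product of the $b_p$ over $p\mid n$ with $B<p\le z$. For these primes, $|g(p)(p^{it/\log D}-1)|\le\kappa\epsilon_p$. Expanding the product that defines $\beta_t$ gives
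\[
|\beta_t|^2\le E_t,\qquad|\beta_t-\beta_0|^2\le\kappa^2E_t.
\]
We have $b_p\le2^{A+4}$. Splitting the primes at $z^{1/(1+|t|)}$, Mertens' estimates give
\begin{equation}\label{bp}
\sum_{B<p\le z}\frac{b_p}p\le\sum_{B<p\le z}\frac{h(p)}p+O_A\bigl(\log(2+|t|)\bigr).
\end{equation}
Lemma~\ref{mean}, applied to $h_2E_t\in\F_{A+4}$, now yields $\sum_{n\le X}h_2(n)E_t(n)\ll_{A}(2+|t|)^{O_A(1)}M$. Since $\int\hat\chi=1$ and $\hat\chi$ decays rapidly, Cauchy's inequality in $t$ gives
\[
\sum_{n\le X}h_2(n)|\beta(n)-\beta_0(n)|^2\ll_{A}v^{-2}M.
\]
For $n\le X$ we have $K_0h_1h_2\le\nu+2K_0h_2|\beta-\beta_0|^2$. The second claim follows once $v$ is large in terms of $A$, $B$ and $\eta$.

\step{The coefficients}
The function $\beta^2$ is a linear combination of the functions $1_{d\mid n}=d^{-1}\sum_{q\mid d}c_q(n)$, where $d\le X^\delta$ is squarefree with prime factors in $(B,z]$. So $\nu$ has the required shape, and $\gamma(q)=\E(\nu c_q)/\varphi(q)$. As $|c_q(n)|\le(q,n)$, we get
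\[
|\gamma(q)|\ll\frac{K_0K_1}{\varphi(q)}\int|\hat\chi(t)|\ \E\bigl[(q,n)E_t(n)\bigr]\,dt.
\]
The mean is an Euler product over $B<p\le z$. Its factor is $1-1/p+b_p$ when $p\mid q$, and $1+(b_p-1)/p\ge1/2$ otherwise. By \eqref{bp}, it is at most
\[
O_A(1)^{\omega(q)}\exp\Bigl(\sum_{B<p\le z}\frac{b_p-1}p\Bigr)\ll_{A,B,v,\delta}O_A(1)^{\omega(q)}(2+|t|)^{O_A(1)}\frac MX.
\]
Finally, $O_A(1)^{\omega(q)}/\varphi(q)\ll_A q^{-3/4}$.
\end{proof}

\section{Bilinear sums. Proof of Theorem~\ref{criterion}}\label{SecBilinear}

In this section $\Phi$ is admissible and, without loss, $|\Phi|\le1$.

\begin{lem}\label{bilinear}
Let $h\in\F_A$ be non-negative and let $\eta\in(0,1)$. There is a $K$, depending only on $A$, $\eta$ and the exponent of $\Phi$, with the following property. Let $\cP$ be a finite set of primes larger than $p_0$, and let $\lambda=(\lambda_p)_{p\in\cP}$ be complex numbers. Then, for all large $X$ and any $X_p\le X$,
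\[
\sum_{n\le X}h(n)\Bigl|\sum_{p\in\cP,\ n\le X_p}\lambda_p\Phi(pn)\Bigr|^2\le\bigl(\eta\|\lambda\|_1^2+K\|\lambda\|_2^2\bigr)M_h(X).
\]
\end{lem}

\begin{proof}
Let $C$ be the exponent of $\Phi$. Use Lemma~\ref{envelope} with $\eta/2$ and $\delta=\min(1/4,\delta(2C,1/8))$. Replacing $h$ by $\nu$ costs at most $\frac\eta2\|\lambda\|_1^2M_h(X)$. We then expand the square.

For the diagonal terms, it suffices that
\[
\sum_{n\le X}\nu(n)\le X|\gamma(1)|+\sum_{1<q\le X^\delta}q^2|\gamma(q)|\ll KM_h(X).
\]
For $p\ne p'$, the sequence $\Psi(n)=\Phi(pn)\overline{\Phi(p'n)}$ has exponent $2C$. For any $X'\le X$,
\[
\Bigl|\sum_{n\le X'}\nu(n)\Psi(n)\Bigr|\le\frac{KM_h(X)}X\sum_{q\le X^\delta}q^{-3/4}\sum_{(a,q)=1}\Bigl|\sum_{n\le X'}\Psi(n)e(an/q)\Bigr|.
\]
By Theorem~\ref{sieve} and dyadic summation, the moduli $q>Q_0$ contribute $O_\Psi(XQ_0^{-1/8})$ to the double sum. For fixed $Q_0$, the others contribute $o(X)$ by \eqref{adm}, uniformly in $X'$. Each off-diagonal term is therefore $o(M_h(X))$, and there are finitely many of them.
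\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Put $h=|f|$ and $M=M_h(X)$. We are free to enlarge $p_0$. Let $\cP$ be the set of primes in $(p_0,2^Jp_0]$, and let $\omega_\cP(n)$ count those that divide $n$. The quantity $\cL=\sum_{p\in\cP}h(p)/p$ tends to infinity with $J$. In what follows $X$ is large in terms of all other parameters, and implied constants depend only on $A$. Lemma~\ref{mean} gives
\begin{equation}\label{tilt}
\sum_{n\le X}h(n)t^{\omega_\cP(n)}\ll e^{-(1-t)\cL}M\qquad(0\le t\le1).
\end{equation}

\step{The decomposition}
Suppose that $\omega_\cP(n)\ge1$ and that no square of a prime of $\cP$ divides $n$. Then we have Ramar\'e's identity
\[
f(n)=\sum_{pm=n,\ p\in\cP}\frac{f(p)f(m)}{1+\omega_\cP(m)}.
\]
The integers with $\omega_\cP(n)=0$ are handled by \eqref{tilt} with $t=0$. The other exceptions have squarefull part larger than $p_0$. For them, both sides are bounded by $\tilde h(n)$, where $\tilde h\in\F_{2A}$ equals $h$ at primes and $\tau^{2A}$ at higher prime powers. By Lemma~\ref{mean},
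\[
\sum_{n\le X}f(n)\Phi(n)=\sum_m\frac{f(m)}{1+\omega_\cP(m)}\sum_{p\in\cP,\ p\le X/m}f(p)\Phi(pm)+O\bigl((e^{-\cL}+p_0^{-1/3})M\bigr).
\]

\step{Cauchy's inequality}
Restrict $p$ to $(y,2y]$, where $y=2^jp_0$ and $0\le j<J$. We have $(1+\omega)^{-2}=\int_0^1t^\omega\log(1/t)\,dt$, so \eqref{tilt} implies
\[
\sum_{m\le X/y}\frac{h(m)}{(1+\omega_\cP(m))^2}\ll\frac M{y\cL^2}.
\]
By Cauchy's inequality and Lemma~\ref{bilinear}, this range of $p$ contributes
\[
\ll\frac M{y\cL}\Bigl(\sqrt\eta\sum_{y<p\le2y}h(p)+\sqrt{Ky}\Bigr).
\]
Summing over $j$, we obtain
\[
\limsup_{X\to\infty}\frac1M\Bigl|\sum_{n\le X}f(n)\Phi(n)\Bigr|\ll e^{-\cL}+p_0^{-1/3}+\sqrt\eta+\frac{\sqrt K}{\cL}.
\]
Let $J\to\infty$, then $\eta\to0$ and $p_0\to\infty$.
\end{proof}

\section{Two dilates of a unipotent orbit}\label{SecDilates}

Let $S(G)$ be the largest quotient of $G$ that is semisimple, centre-free and without compact factors. We use the following known results.

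\begin{itemize}
\item[(R)] (Ratner \cite{Ratner}.) The closure of $\{u_tx:t\in\R\}$ is an orbit $Hx$ of a closed connected subgroup $H$ containing the $u_t$. It carries an $H$-invariant probability measure. This measure is ergodic, and it is the limit distribution of the orbit in both time directions. The same holds for the powers of a single $u_t$, except that $H$ may be disconnected.
\item[(L1)] For a closed normal subgroup $N$, the group $N\Gamma$ is closed if and only if $N\cap\Gamma$ is a lattice in $N$. The image of $\Gamma$ in $G/N$ is then a lattice \cite[Theorem~1.13]{Rag}.
\item[(L2)] The image of $\Gamma$ in $S(G)$ is a lattice; see \cite{Geng} and \cite[Chapter~V]{Rag}. Lattices in $S(G)$ are finitely generated and commensurable with products of irreducible lattices \cite{Rag,MargulisBook}.
\item[(L3)] (Auslander.) If the product of $\Gamma$ and the radical of $G$ is dense, then $G$ is solvable \cite[Theorem~8.24]{Rag}. (Mostow.) If $G$ is solvable, the product of $\Gamma$ and the nilradical is closed \cite[Theorem~3.3]{Rag}.
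\item[(L4)] (Margulis, Borel; see \cite[Chapter~IX]{MargulisBook} and \cite[Chapter~6]{Zimmer}.) An irreducible lattice $\Lambda$ in $S=S(G)$ has finite index in its commensurator, or is arithmetic. In the second case there is an adjoint $\Q$-group $\mathbf G$ such that $\mathbf G(\R)^0$ is the product of $S$ and a compact group. The projection to $S$ of the integer points of $\mathbf G(\R)^0$ is commensurable with $\Lambda$, and the projection of the rational points is the commensurator of $\Lambda$.
\end{itemize}

In this section we write $u_t=\exp(tU)$. We assume that $x$ is the identity coset and that its orbit is dense in $Y$.

\begin{lem}\label{nilpotent}
If $S(G)$ is trivial, then $G$ is nilpotent.
\end{lem}

\begin{proof}
The Lie algebra of $G$ modulo its radical is compact and semisimple, so it has no non-zero ad-nilpotent element. Hence $U$ lies in the radical, and $G$ is solvable by (L3). Being ad-nilpotent, $U$ then lies in the nilradical. The orbit of $x$ under the nilradical is dense, and it is closed by (L3). So the nilradical is $G$.
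\end{proof}

The next lemma is a version of the commensurator argument of \cite{BSZ} and \cite{Peckner}.

\begin{lem}\label{scaling}
Assume that $G=S(G)$ is non-trivial and that $\Gamma$ is irreducible. Consider the rationals $\lambda>0$ for which some automorphism $\phi$ of $G$ satisfies $d\phi(U)=\lambda U$, with $\phi(\Gamma)$ commensurable with $\Gamma$. Only finitely many primes occur in their factorisations.
\end{lem}

\begin{proof}
The outer automorphism group of $G$ is finite. So some power $\phi^j$ is conjugation by an element $g$ of the commensurator, and $(\Ad g)U=\lambda^jU$.

Suppose first that $\Gamma$ has finite index in its commensurator, which is then finitely generated. In a basis containing $U$, the entries of its adjoint action lie in a finitely generated subring of $\R$. This ring contains $\lambda^{\pm j}$, so every prime occurring in $\lambda$ is invertible in it. By the Nullstellensatz, the ring maps to a finitely generated subring of a number field. Hence only finitely many primes are invertible in it.

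Suppose next that $\Gamma$ is arithmetic and $\lambda\ne1$. Lift $g$ to $\mathbf G(\Q)$. Consider the sum of the generalised eigenspaces of $\Ad g$ for the eigenvalues $\lambda^{ij}$, $i\ge1$. It is a rational subalgebra of ad-nilpotent elements, and it contains $U$. It is therefore the Lie algebra of a unipotent $\Q$-subgroup $\mathbf V$. Since $\mathbf V(\R)/\mathbf V(\Z)$ is compact, the orbit of $x$ lies in a compact orbit of a nilpotent subgroup of $G$. This contradicts density.
\end{proof}

Consider the closed connected normal subgroups $N$ such that $G/N$ is nilpotent and $N\Gamma$ is closed. If $N$ and $N'$ are two of them, then $\Gamma$ has discrete image in $G/N\times G/N'$, so $(N\cap N')^0$ is another one. There is thus a smallest such subgroup, and from now on $N$ denotes it.

\begin{lem}\label{joining}
There is a $p_0$ such that, for all distinct primes $p,p'>p_0$ and all real $\theta$, the limit distribution of $(u_{pt}x,u_{p't}x,\theta t)$ in $Y\times Y\times\R/\Z$ is invariant under $N\times\{1\}\times\{0\}$.
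\end{lem}

\begin{proof}
Let $H\subset G\times G\times\R$ be the group given by (R). Then $\Delta=H\cap(\Gamma\times\Gamma\times\Z)$ is a lattice in $H$. The first two marginals of the limit measure are $\sigma_x$, so the first two projections map $H$ onto $G$. They map $\Delta$ onto subgroups $\Delta_1,\Delta_2$ of $\Gamma$. Each $G/\Delta_i$ is a quotient of $H/\Delta$ and so has finite volume. Hence $\Delta_i$ has finite index in $\Gamma$.

Let $N_1=\{g:(g,1,0)\in H\}$, a closed normal subgroup of $G$. The projection of $\Delta$ to the last two coordinates is discrete. By (L1) in $H$ and then in $G$, the group $N_1\Gamma$ is closed. If $S(G/N_1)$ is trivial, then $G/N_1$ is nilpotent by Lemma~\ref{nilpotent}. In that case $N\subset N_1^0$, and we are done.

\step{A common semisimple quotient}
Otherwise, (L2) provides an epimorphism $\rho_1:G\to S$ which kills $N_1$. Here $S=S(S)$ is non-trivial and $\rho_1(\Gamma)$ is an irreducible lattice. Consider the map $(g_1,g_2,s)\mapsto\rho_1(g_1)$ on $H$. The kernel of the second projection is abelian modulo $N_1\times\{1\}\times\{0\}$. Its image is thus an abelian normal subgroup of $S$, hence trivial. So there is an epimorphism $\rho_2:G\to S$ with $\rho_1(g_1)=\rho_2(g_2)$ on $H$. In particular $\rho_1(\Delta_1)=\rho_2(\Delta_2)$, and we find that
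\begin{equation}\label{bad}
\begin{gathered}
\rho_1(\Gamma)\text{ and }\rho_2(\Gamma)\text{ are commensurable irreducible lattices},\\
p\,d\rho_1(U)=p'\,d\rho_2(U).
\end{gathered}
\end{equation}

\step{Finiteness}
Condition \eqref{bad} does not involve $\theta$. We show that only finitely many primes occur in its solutions with $p\ne p'$. The kernel of $\rho_i$ is the preimage of a product of simple factors of $S(G)$, so it has finitely many possible values. Fix both kernels and one solution $(\rho_1,\rho_2,p,p')$.

Any other solution with these kernels has the form $(\phi_1\rho_1,\phi_2\rho_2,r,r')$, where $\phi_1,\phi_2$ are isomorphisms. The automorphism $\phi_2^{-1}\phi_1$ of $S$ sends $\rho_1(\Gamma)$ to a commensurable lattice, and it multiplies $d\rho_1(U)$ by $r'p/(rp')$. Since $r\ne r'$, Lemma~\ref{scaling} confines $r$ and $r'$ to a finite set.
\end{proof}

\section{Decomposing an orbit. Proof of Theorems~\ref{squares} and~\ref{mult}}\label{SecOrbit}

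We return to an arbitrary point $x$.

\begin{lem}\label{complexity}
If $F$ is smooth with compact support, then $F(u_nx)$ has polynomial complexity.
\end{lem}

\begin{proof}
Let $d=\dim G$. We have $\|\Ad u_j\|\ll\ell^{d-1}$ for $|j|\le\ell$, and $|F(\exp(w)y)-F(y)|\ll\|w\|$. Cover the support of $F$ by $O(\ell^{d^2})$ sets $\{\exp(w)y_i:\|w\|\le\ell^{-d}\}$.

A block of length $\ell$ is either zero, or $u_{n+j_0}x=\exp(w)y_i$ for some $j_0\le\ell$, some $i$ and some such $w$. In the second case, $u_{n+j}x=\exp((\Ad u_{j-j_0})w)\,u_{j-j_0}y_i$. The block is then within $O(1/\ell)$ of $(F(u_{j-j_0}y_i))_{j\le\ell}$.
\end{proof}

\begin{lem}\label{decomposition}
There are an integer $W\ge1$ and a $W$-periodic sequence $(\mu_n)_{n\in\Z}$ of homogeneous measures with the following properties.
\begin{enumerate}
\item If $m\ne0$ is a multiple of $W$, then $(u_{n+jm}x)_{j\ge1}$ has limit distribution $\mu_n$, and $\mu_n$ is ergodic under $u_m$.
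\item If $F$ is continuous with compact support, then $\Phi_F(n)=F(u_nx)-\mu_n(F)$ is a uniform limit on $\Z$ of finite sums of sequences $\Phi$ such that both $\Phi(n)$ and $\Phi(-n)$ are admissible.
\item If $x$ is aperiodic, then $W=1$ and $\mu_0=\sigma_x$.
\end{enumerate}
\end{lem}

\begin{proof}
By (R), we may replace $Y$ by the orbit closure. Passing to the universal cover, we may assume that $G$ is simply connected and that we are in the setting of Section~\ref{SecDilates}. We may also assume that $F$ is smooth.

Write $Z=G/N\Gamma=L/\Lambda$, where $L=G/N$ is nilpotent and simply connected. The fibres of $Y\to Z$ are the orbits of $N$. By (L1), each carries a unique $N$-invariant probability measure, and $G$ permutes these measures. Integrating $F$ over the fibres therefore gives a smooth function $F_Z$ on the compact manifold $Z$. Put $F'=F-F_Z$. By Lemma~\ref{complexity}, all the sequences considered below have polynomial complexity.

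To obtain \eqref{adm} for the sequence attached to a bounded uniformly continuous function $\Psi$, in both time directions, it suffices to show that
\begin{equation}\label{cont}
\frac1T\int_0^T\Psi(u_{pt}x)\overline{\Psi(u_{p't}x)}\,e(\theta t)\,dt\to0\qquad(T\to\pm\infty)
\end{equation}
for all real $\theta$. Indeed, we may then insert any continuous $1$-periodic weight, and take it concentrated near the integers.

\step{The part with mean zero on the fibres}
Let $p,p'>p_0$ be distinct primes. By Lemma~\ref{joining}, the conditional measures of the limit distribution over $Z\times Y\times\R/\Z$ are the invariant measures on the fibres. The function $F'$ has mean zero on each fibre. This proves \eqref{cont} for $\Psi=F'$.

\step{The nilpotent part}
Let $L=L_1\supset L_2\supset\cdots$ be the lower central series, with Lie algebras $\mathfrak l_s$. Take Fej\'er means along the last central torus, pass to the quotient, and repeat. This approximates $F_Z$ uniformly by a constant plus finitely many smooth functions $\Psi$ of the following type. For some $s\ge1$, the function $\Psi$ is invariant under $L_{s+1}$, and
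\[
\Psi(\exp(w)z)=e(\xi(w))\Psi(z)\qquad(w\in\mathfrak l_s)
\]
for a non-zero linear form $\xi$.

Suppose that $s\ge2$. We may assume that $L_{s+1}$ is trivial. Let $\mathfrak h$ be the Lie algebra given by (R) for $(u_{pt}x,u_{p't}x,\theta t)$ in $Z\times Z\times\R/\Z$. The orbit of $x$ is dense in the torus $L/L_2\Lambda$. So the image of $\mathfrak h$ in $(\mathfrak l_1/\mathfrak l_2)^2$ consists of all the pairs $(pv,p'v)$. Taking brackets of $s$ elements, we see that $\mathfrak h$ contains $(p^sw,p'^sw,0)$ for all $w\in\mathfrak l_s$. The corresponding translation preserves the limit measure and multiplies the integrand by $e((p^s-p'^s)\xi(w))$. Hence \eqref{cont} holds whenever $p\ne p'$.

Suppose that $s=1$. Then $\Psi(u_tx)$ is a multiple of $e(\alpha t)$, where $\alpha\ne0$ is an eigenvalue of the flow on the torus $L/L_2\Lambda$. If $\alpha$ is irrational, then $e(\pm\alpha n)$ is admissible. The eigenvalues of this torus flow form a finitely generated group, so the rational ones lie in $W^{-1}\Z$ for some $W$ independent of $F$. If $x$ is aperiodic, no non-zero rational occurs, and we take $W=1$.

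\step{Conclusion}
For each $\ve>0$ we have found a $W$-periodic sequence $\pi$ such that $F(u_nx)-\pi(n)$ is within $\ve$ of a finite sum of sequences as in (2). If $\Phi$ is admissible and $\theta$ is rational, then $\Phi(n)e(n\theta)$ is admissible. So Theorem~\ref{criterion} with $f=1$ shows that $\Phi$ has mean zero on every arithmetic progression.

The limit distribution in (1) exists, and is homogeneous and ergodic, by (R). By what precedes, it gives $F$ a mean within $\ve$ of $\pi(n)$, whatever $m$ is. This proves (1) and (2). If $x$ is aperiodic, then $\pi$ is a constant within $\ve$ of $\sigma_x(F)$, because $F'$ and the functions $\Psi$ have integral zero. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mult}]
When $F$ has compact support, combine Lemma~\ref{decomposition}, Theorem~\ref{criterion} and Lemma~\ref{mean}. In general, choose a continuous $F_0:Y\to[0,1]$ with compact support such that $\mu_n(F_0)\ge1-\ve$ for all $n$. The result for the pair $(|f|,F_0)$ shows that replacing $F$ by $FF_0$ changes the sum by $O(\ve M_f(X))$ for large $X$. We then use the result for the pair $(f,FF_0)$.
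\end{proof}

\begin{proof}[Proof of Theorem~\ref{squares}]
The characteristic function $b$ of $\mathcal B$ is multiplicative. By Landau's theorem and Mertens' estimates,
\[
\#(\mathcal B\cap[1,X])\asymp X/\sqrt{\log X}\asymp M_b(X).
\]
The proportion of $\mathcal B$ in each class $r$ modulo $W$ has a limit $\beta_r$. For reduced classes this is due to K.~Prachar \cite{Prachar}. The general case follows by writing $n=dn'$, where $d$ is composed of primes dividing $W$ and $(n',W)=1$, and by dominated convergence in $d$. Theorem~\ref{mult} gives the result with $\mu=\sum_{r\bmod W}\beta_r\mu_r$.
\end{proof}

\section{Polynomial times. Proof of Theorem~\ref{poly}}\label{SecPoly}

After an invertible rational affine change of variables, $P(\mathbf n)=c_0+cR(v)$ with $c_0,c\in\Q$ and $c\ne0$. Here $v$ runs over a finite union of classes modulo some $m$ in $\Z^k$, and $R$ is of one of three types. The $a_i$ below are non-zero integers.
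\begin{itemize}
\item[(a)] $R=a_1v_1^2+\dots+a_rv_r^2+v_{r+1}$, with $r\ge1$.
\item[(b)] $R=a_1v_1^2+\dots+a_rv_r^2$, with $r\ge3$.
\item[(c)] $R$ is the norm $\Nm$ of a ring $\cO\simeq\Z^d$, evaluated at the first $d$ variables. The ring $\cO$ is either the ring of integers of a number field, or $\Z\times\Z$ with $\Nm(a,b)=ab$.
\end{itemize}
Quadratic forms of rank two are of type (c).

We replace $u_t$ by $u_{ct}$ and $x$ by $u_{c_0}x$. This changes neither $\sigma_x$ nor aperiodicity. We may assume that $W\mid m$, so that $\mu_{R(v)}$ is constant on each class $v\equiv v_0\pmod m$. It is then enough to prove that
\begin{equation}\label{goal}
\sum_{v\equiv v_0\ (m)}\phi(v/T)\,\Phi_F(R(v))=o(T^k).
\end{equation}
Here $F$ is continuous with compact support, and $\phi$ ranges over a family whose span approximates the characteristic functions of Jordan measurable sets. The limit distribution is then the average of the measures $\mu_{R(v_0)}$ over the classes that occur.

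\begin{proof}[Proof of \eqref{goal} for types (a) and (b)]
We take $\phi=\prod\phi_i(v_i)$, with each $\phi_i$ smooth and compactly supported in $\R\setminus\{0\}$. Write the sum as $T^k\sum_nw(n)\Phi_F(n)$, so that $w$ is supported on $|n|\ll T^2$. For a multiple $m'$ of $m$, let $w'(n)=\ell^{-1}\sum_{j\le\ell}w(n-m'j)$. We claim that $\|w\|_2\ll1/T$, and that for each $\eta>0$ there is an $m'$ with
\[
\limsup_{T\to\infty}T\|w-w'\|_2\le\eta\qquad\text{for every fixed }\ell.
\]

For type (a), fix $n$ and all variables except $v_1$ and $v_{r+1}$. Since $|v_1|\asymp T$, only $O(1)$ pairs $(v_1,v_{r+1})$ contribute. So $w\ll T^{-2}$. Shifting $v_{r+1}$ shows that $w-w'\ll_\ell T^{-3}$ when $m'=m$.

For type (b), we use Weyl's inequality for smooth quadratic sums, which follows from Poisson summation. It gives
\[
\hat w(a/q+\beta)\ll\bigl(q(1+T^2|\beta|)\bigr)^{-3/2}\qquad\bigl((a,q)=1,\ q\le T,\ |\beta|\le1/(qT)\bigr).
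\]
These arcs cover the circle, so $\int|\hat w|^2\ll T^{-2}$. The part where $q>Q$ or $|\beta|>Q/T^2$ contributes $O(T^{-2}/Q)$. If $m'=Q!\,m$, the multiplier $\ell^{-1}\sum_je(m'j\alpha)$ tends to $1$ uniformly on the remaining part. The claim follows from Parseval's identity.

Cauchy's inequality and Lemma~\ref{decomposition}(1) now give
\[
\limsup_{T\to\infty}\Bigl|\sum_nw(n)\Phi_F(n)\Bigr|\ll\eta+\max_n\Bigl\|\frac1\ell\sum_{j\le\ell}F\circ u_{m'j}-\mu_n(F)\Bigr\|_{L^2(\mu_n)}.
\]
The last term tends to $0$ as $\ell\to\infty$, by the mean ergodic theorem.
\end{proof}

\begin{proof}[Proof of \eqref{goal} for type (c)]
Taking product weights, we may discard the variables that do not appear in $R$, so $k=d$. Let $\phi$ be continuous with compact support in $(\cO\otimes\R)^\times$, and assume that the norm has constant sign on this support. Let $\cK\subset(\cO\otimes\R)^\times$ be a compact neighbourhood of the support. By Lemma~\ref{decomposition}(2), it suffices to show that
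\[
S=\sum_{v\equiv v_0\ (m)}\phi(v/T)\,\Phi(|\Nm v|)=o(T^d)
\]
for every admissible $\Phi$ with $|\Phi|\le1$. Below, $T$ is large in terms of all other parameters.

\step{Extracting a prime}
Let $\Pi$ be a finite set of elements $\varpi\equiv1\pmod m$ of $\cO$ whose norms are distinct primes larger than $p_0$. We can make $\cL=\sum_{\varpi\in\Pi}1/\Nm\varpi$ as large as we wish, as follows.

For $\Z\times\Z$, take $\varpi=(p,1)$ with $p\equiv1\pmod m$. For a number field, take totally positive generators of prime ideals of degree one in the trivial narrow ray class modulo $m$. By the unit theorem, we may choose them so that $\varpi/(\Nm\varpi)^{1/d}$ lies in a fixed compact subset of $(\cO\otimes\R)^\times$.

The conditions $\varpi\mid v$ are independent of one another and of the class of $v$ modulo $m$. Hence, if $\omega_\Pi(v)$ counts the $\varpi\in\Pi$ dividing $v$, the sum of $(\omega_\Pi(v)-\cL)^2$ over the relevant $v$ is $O(\cL T^d)$. Therefore
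\[
S=\frac1\cL\sum_{\varpi\in\Pi}\ \sum_{w\equiv v_0\ (m)}\phi(\varpi w/T)\,\Phi(\Nm\varpi\cdot|\Nm w|)+O\bigl(T^d/\sqrt\cL\bigr).
\]

\step{Separating the variables}
Let $\eta>0$. Split the elements of $\Pi$ with norm in a dyadic interval into $O_\eta(1)$ cells $\mathcal C$, in each of which the quotients $\varpi/\varpi'$ are close to $1$. Choose an element $\varpi_0$ in each cell. By uniform continuity, we may replace $\phi(\varpi w/T)$ by $\phi(\varpi_0w/T)$ at a total cost $O(\eta T^d)$. Thus
\begin{equation}\label{cells}
S\ll\frac1\cL\sum_{\mathcal C}\sum_n\rho(n)\Bigl|\sum_{\varpi\in\mathcal C}\Phi(n\Nm\varpi)\Bigr|+\bigl(\eta+\cL^{-1/2}\bigr)T^d.
\end{equation}
Here $\rho(n)$ counts the $w\in\cO$ with $\varpi_0w\in T\cK$ and $|\Nm w|=n$. It is supported on $n\le X$, where $X\asymp T^d/\Nm\varpi_0$.

\step{Majorising $\rho$}
Let $h(n)$ be the number of ideals of $\cO$ of norm $n$, so that $h\in\F_d$. We claim that there is a $K_1\ge1$, depending only on $\cO$, $\cK$ and $\eta$, such that
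\begin{equation}\label{rho}
\sum_n\Bigl(\rho(n)-K_1\frac X{M_h(X)}h(n)\Bigr)_+\le\eta X.
\end{equation}
For a number field, $M_h(X)\asymp X$ by the prime ideal theorem. Moreover $\rho\ll h$, since two elements $w$ that generate the same ideal differ by a unit in the compact set $\cK\cK^{-1}$. For $\Z\times\Z$, we have $h=\tau$ and $M_h(X)\asymp X\log X$, and \eqref{rho} follows from Lemma~\ref{divisor}.

\step{Conclusion}
Use \eqref{rho}, Cauchy's inequality, Lemma~\ref{mean}, and Lemma~\ref{bilinear} with $(\eta/K_1)^2$ in place of $\eta$. The sum over $n$ in \eqref{cells} is then $\ll X(\eta|\mathcal C|+K_2|\mathcal C|^{1/2})$, where $K_2$ does not depend on $\Pi$. Since $|\mathcal C|\ll\Nm\varpi_0$, summing over the cells gives
\[
\limsup_{T\to\infty}T^{-d}|S|\ll\eta+\cL^{-1/2}+O_\eta(K_2/\cL).
\]
Let $\cL\to\infty$ and then $\eta\to0$. This completes the proof of Theorem~\ref{poly}.
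\end{proof}

\section{Appendix: a localised divisor function}

The next proof restricts a second moment to integers whose prime factors are regularly distributed. This device is standard in the study of the Erd\H os--Hooley function; see \cite{HT,KT}.

\begin{lem}\label{divisor}
Let $c>1$ and $\eta>0$. There is a $K$ such that the following holds for all large $T_1$ and all $T_2\in[T_1,T_1^2]$. If $\rho(n)$ counts the factorisations $n=ab$ with $a/T_1$ and $b/T_2$ in $[1/c,c]$, then
\[
\sum_n\Bigl(\rho(n)-\frac{K\tau(n)}{\log T_1}\Bigr)_+\le\eta T_1T_2.
\]
\end{lem}

\begin{proof}
Let $\Omega(n,V)$ count the prime factors of $n$ larger than $V$, with multiplicity. Call $n$ \emph{regular} if $\Omega(n)-\omega(n)\le C$ and
\[
\Omega(n,V)\ge\frac95\log\frac{\log T_1}{\log V}-C\qquad(2\le V\le T_1).
\]

\step{Most products are regular}
Let $V_j=T_1^{e^{-j}}\ge2$ with $j\ge0$. Apply Lemma~\ref{mean} to $0.9^{\Omega(n,V_j)}$. It shows that the proportion of $a\le cT_1$ with $\Omega(a,V_j)<0.9j-C'$ is
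\[
\ll0.9^{C'}\bigl(0.9^{-0.9}e^{-0.1}\bigr)^j.
\]
The same holds for $b\le cT_2$. This bound is summable in $j$, since $0.9^{-0.9}<e^{0.1}$. Also, $\Omega(ab)-\omega(ab)$ has bounded mean. So for $C$ large in terms of $c$ and $\eta$, at most $\eta T_1T_2/2$ pairs $(a,b)$ have an irregular product.

We have $(\rho-K\tau/\log T_1)_+\le\rho^2\log T_1/(K\tau)$. It therefore remains to show that
\begin{equation}\label{second}
\sum_{n\text{ regular}}\frac{\rho(n)^2}{\tau(n)}\ll_{c,C}\frac{T_1T_2}{\log T_1}.
\end{equation}

\step{The second moment}
Each solution of $n=ab=a'b'$ has the form $a=x_1x_2$, $a'=x_1x_3$, $b=x_3x_4$, $b'=x_2x_4$. Suppose that $y\le x_2<2y$, where $y$ is a power of $2$. Then $x_3\ll y$, $x_1\ll T_1/y$ and $x_4\ll T_2/y$.

Put $V=\max(2,\min(y,T_1/y))$. Let $g$ be completely multiplicative, with $g(p)=1/2$ for $p\le V$ and $g(p)=3/4$ for $p>V$. For regular $n$,
\[
\frac1{\tau(n)}\le2^{C-\Omega(n)}\ll_Cg(n)\Bigl(\frac{\log V}{\log T_1}\Bigr)^{\vartheta},\qquad\vartheta=\frac95\log\frac32>\frac12.
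\]
By Lemma~\ref{mean}, for $X\ge V$,
\[
\sum_{n\le X}g(n)\ll\frac{X}{(\log V)^{1/2}}\Bigl(\frac{\log V}{\log X}\Bigr)^{1/4}.
\]
After enlarging them by constant factors, all four ranges have length at least $V$, and two have length at least $\sqrt{T_1}$. So this value of $y$ contributes
\[
\ll T_1T_2(\log V)^{\vartheta-3/2}(\log T_1)^{-\vartheta-1/2}.
\]
Each dyadic size of $V$ comes from $O_c(1)$ values of $y$. Since $\vartheta-3/2>-1$, summing over $y$ gives \eqref{second}.
\end{proof}

\end{document}
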